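\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\hS}{\widehat S}
\newcommand{\Sf}{\operatorname{Sf}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
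\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Casson Invariants of 4-Manifolds for Gauge Groups of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a gauge theoretic invariant $\lambda_G(X)$ for every compact, simply connected Lie group $G$ and every closed, oriented, smooth 4-manifold $X$ with $\chi+\sigma=0$. It counts irreducible flat connections and includes correction terms from the reducibles. When $b^+=0$, these terms are explicit polynomials in a periodic spectral flow. For $G=SU(3)$ and $X=S^1\times Y$, with $Y$ an integral homology 3-sphere, the invariant equals the $SU(3)$ Casson invariant of Boden and Herald. For $G=SU(2)$ it extends the invariant of Furuta and Ohta.
\end{abstract}

\maketitle

\section{Introduction}

Casson's invariant counts the irreducible $SU(2)$ representations of the fundamental group of an integral homology 3-sphere $Y$, and Taubes \cite{T1} recast it as a count of perturbed flat connections. For groups of higher rank, irreducible connections can be born from reducible ones as the perturbation varies. Boden and Herald \cite{BH} overcame this for $SU(3)$ with a correction term built from spectral flow. Variants with better integrality properties appear in \cite{BHK,CLM}. Bai and Zhang \cite{BZ} later proved that correction terms exist for every $SU(n)$, again on integral homology 3-spheres.

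One can also generalize Casson's invariant by raising the dimension. Furuta and Ohta \cite{FO} counted irreducible flat $SU(2)$ connections on 4-manifolds with the $\ZZ[\ZZ]$-homology of $S^1\times S^3$; see \cite{RS} for a survey and \cite{Ma} for a weaker homological hypothesis. These hypotheses keep the reducibles away from the irreducibles. Kronheimer's $SU(N)$ Donaldson invariants \cite{K} avoid reducibles by the choice of bundle. For the trivial $SU(3)$ bundle no such separation is available, even on $S^1\times Y$, and we know of no earlier four-dimensional version of the invariant of \cite{BH}. This article constructs one, for every simply connected group and every closed 4-manifold whose flat moduli space has expected dimension zero.

The three-dimensional arguments use that the linearized equation is self-adjoint and that generic solutions are isolated. Both facts fail in dimension four, where a reducible can be twisted by flat line bundles and so moves in a torus of solutions. Our method has three parts. We divide by a maximal torus instead of by $G$, following an idea of Martin \cite{Mar}. We use only perturbations which respect twisting. Finally, we replace spectral flow by a winding number around the twisting circles, in the spirit of the periodic correction term of Mrowka, Ruberman and Saveliev \cite{MRS} in Seiberg--Witten theory. The polynomial which combines the winding numbers is modelled on the product in the Euler ring of a torus \cite{tD}, whose relevance to Casson invariants is noted in \cite{BZ}.

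The rest of this section fixes notation and states the result. Section 2 introduces twisting and the perturbations, and Section 3 describes generic paths of perturbations. Section 4 treats orientations and the periodic spectral flow, and ends with the bifurcation formula on which everything depends. Section 5 defines the invariant and proves Theorem \ref{main}. The last section constructs the perturbations needed for transversality.

\subsection{Gauge theory in dimension four}

Throughout, $X$ is a closed, connected, oriented, smooth 4-manifold with
$$\chi(X)+\sigma(X)=2(1-b_1+b^+)=0.$$
We fix a homology orientation, that is, a homotopy class of isomorphisms $H^1(X;\RR)\to H^0(X;\RR)\oplus H^+(X)$. If $b^+=0$, then $b_1=1$, and this amounts to a choice of generator of $H^1(X;\ZZ)$.

Let $G$ be a compact, connected, simply connected Lie group of rank $r$, with maximal torus $T$ and Weyl group $W$. Choose a Riemannian metric and a base point $x_0$ on $X$. Let $\cA$ be the space of $L^2_3$ connections on $X\times G$, and let $\theta$ be the product connection. The $L^2_4$ gauge group $\cG$ acts by $g\cdot A=gAg^{-1}+g\,dg^{-1}$. Write $\cG_0$ for the subgroup where $g(x_0)=1$. Then $\cB=\cA/\cG_0$ is a Hilbert manifold on which $G$ acts. The flat connections form a compact subset $Z\cong\Hom(\pi_1X,G)$ of $\cB$ with finitely many components. A connection is \emph{irreducible} if its stabilizer is finite. The operator
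$$D_A=(-d_A^*,\,d_A^+):\Omega^1(X;\fg)\to\Omega^0(X;\fg)\oplus\Omega^+(X;\fg)$$
has index $-\dim G\cdot(1-b_1+b^+)$. So our hypothesis on $X$ says precisely that the expected dimension of $Z/G$ is zero.

\subsection{Main result}

We first recall the invariant of \cite{BH}. For an integral homology 3-sphere $Y$ and a small generic holonomy perturbation $h$, it is
\begin{equation}\label{BH}
\begin{split}
\lambda_{BH}(Y)={}&\sum_{[A]\in\cM_h^*}(-1)^{\Sf(\theta,A)}\\
&+\frac12\sum_{[A]\in\cM_h^r}(-1)^{\Sf(\theta,A)}\bigl(\Sf_{\fh^\perp}(\theta,A)-4\CS(\widehat A)+2\bigr).
\end{split}
\end{equation}
The two sums run over the irreducible perturbed flat $SU(3)$ orbits and over those with stabilizer $U(1)$. Here $\fh^\perp\cong\CC^2$ is the complement of $s(u(2)\times u(1))$ in $su(3)$, and $\widehat A$ is a flat connection near $A$. As in \cite[Definition 4.1]{BH}, $\Sf$ is the spectral flow from $K_\theta+\delta$ to $K(A,h)-\delta$, where $K$ is the extended Hessian and $\delta>0$ is small.

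The sign of the second sum depends on this convention. We have written the combination $\lambda'+\lambda''$ to which the cobordism argument of \cite[\S5]{BH} applies. The minus sign printed in \cite[Theorem 1]{BH} is the appropriate one if the one-dimensional kernel at a reducible is instead counted as positive.

In the formula below, $S$ runs over the subtori of $T$ whose Lie algebras $\fs$ are intersections of root hyperplanes. The sets $C$ partition the perturbed solutions whose stabilizer in $T$ has identity component $S$, and $e(C)$ is a rational signed count. To each nonzero weight $\pm\alpha$ of $S$ on $\fg$ we attach a real number $n_\alpha(C)$, the periodic spectral flow. The set $I$ runs over the bases of $\fs^*$ formed from these weights, taken up to sign.

\begin{theorem}\label{main}
For every such $G$ and $X$ there is a real number $\lambda_G(X)$ which depends only on $G$ and on the oriented, homology oriented diffeomorphism type of $X$. If $b^+=0$, then for every small regular perturbation
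\begin{equation}\label{formula}
\lambda_G(X)=\frac1{|W|}\sum_S\sum_C(-1)^{\dim S}\,e(C)\sum_I\prod_{\alpha\in I}n_\alpha(C)\;-\;c_G,
\end{equation}
where the constant $c_G$ is fixed by $\lambda_G(S^1\times S^3)=0$. If $b^+>0$, then $\lambda_G(X)$ is the rational number of Definition \ref{defplus}. The invariant has the following properties.
\begin{enumerate}
\item[(i)] Apart from the normalizing constant, $\lambda_G(X)$ is a sum of contributions from the components of $Z$. A component consisting of irreducibles contributes its orbifold Euler number. In particular, an irreducible flat orbit $[A]$ with $D_A$ invertible contributes $\pm1/|\Stab A|$.
\item[(ii)] Suppose $H_1(X;\ZZ)=\ZZ$ and $H^1(X;\CC_z)=0$ for every nontrivial unitary character $z$. If $\lambda_G(X)\ne0$, then $\pi_1X$ has a representation in $G$ with nonabelian image.
\item[(iii)] If $X$ is a $\ZZ[\ZZ]$-homology $S^1\times S^3$, then $\lambda_{SU(2)}(X)=2\lambda_{FO}(X)$, up to a universal sign.
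\item[(iv)] If $Y$ is an integral homology 3-sphere, then $\lambda_{SU(3)}(S^1\times Y)=\lambda_{BH}(Y)$.
\end{enumerate}
\end{theorem}

By (iv), the invariant of \cite{BH} is the product case of a smooth invariant of 4-manifolds. It can be computed from any metric on $S^1\times Y$, and from perturbations which are not gradients. The theorem also applies to the mapping torus of every orientation preserving diffeomorphism of a closed oriented 3-manifold, and to the surgery on every 2-knot in $S^4$.

We do not compare $\lambda_{SU(n)}(S^1\times Y)$ for $n\ge4$ with the invariants of \cite{BZ}, whose weights are not unique. We also leave open whether there is an integer valued version along the lines of \cite{BHK}.

\section{Perturbations}

In this section we pass from $G$ to $T$, describe twisting, and define the perturbations.

\subsection{Passing to the maximal torus}

Let $E\to\cB$ be the sum of $\cA\times_{\cG_0}\Omega^+(X;\fg)$, completed in $L^2_2$, and the product bundle with fiber $\fg/\ft$. Define
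$$\Phi([A])=(F_A^+,0).$$
This is a $T$-equivariant Fredholm section of index $\dim\fg-\dim\fg/\ft=r$. By Chern--Weil theory $\|F_A\|_{L^2}^2=2\|F_A^+\|_{L^2}^2$, so its zero set is $Z$.

At the connection $A$, we measure forms by the Sobolev norms built from $\nabla_A$. This gives $\cB$ a $T$-invariant Riemannian metric. It also gives $E$ a $T$-invariant metric, and a connection whose horizontal spaces are orthogonal to the $\cG_0$-orbits. For $\xi\in\fg$, let $\xi_A\in\Omega^0(X;\fg)$ be the section with value $\xi$ at $x_0$ which minimizes $\|d_A\xi_A\|$. It depends smoothly on $A$, and it is the parallel extension of $\xi$ whenever there is one.

Call a subtorus $S\subset T$ \emph{special} if $\fs$ is an intersection of root hyperplanes; this includes $T$ and $\{1\}$. If a subtorus fixes $[A]$, then the holonomy of $A$ lies in its centralizer, so the connected center of that centralizer also fixes $[A]$. Hence the identity component of every stabilizer in $T$ is special. Let $\cB^S$ be the fixed set of $S$ and $E^S\to\cB^S$ the fixed subbundle. Let $\cB_S\subset\cB^S$ be the open set where the identity component of the stabilizer equals $S$.

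Let $R_S$ be the set of nonzero weights of $S$ on $\fg\otimes\CC$. For $[A]\in\cB^S$ and $\alpha\in R_S$ there is an $A$-parallel subbundle $V_\alpha\subset X\times(\fg\otimes\CC)$ on which $u_A$ acts as $2\pi i\alpha(u)$ for all $u\in\fs$. A \emph{line} is a one-dimensional subspace $\ell\subset\fs^*$ meeting $R_S$. Its annihilator is the Lie algebra of a special torus $S_\ell$ of codimension one in $S$. Choose a half $R_S^+$ of $R_S$ cut out by a generic linear functional. Then the part of $X\times\fg$ moved by $S$ is identified with the complex bundle $\bigoplus_{\alpha\in R_S^+}V_\alpha$.

\subsection{Twisting}

From now until Subsection \ref{plus} we assume $b^+=0$, except that Subsection \ref{orient} applies in general. Choose $f:X\to\RR/\ZZ$ with $f(x_0)=0$ such that $a=df$ represents the chosen generator of $H^1(X;\ZZ)$. For $[A]\in\cB^S$ and $u\in\fs$, the \emph{twist} of $[A]$ by $u$ is
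$$[A+a\otimes u_A]\in\cB^S .$$
If $\exp u=1$, then $\exp(fu_A)\in\cG_0$ carries $A+a\otimes u_A$ to $A$. So twisting is an action of a second copy $\hS$ of $S$. It lifts to $E^S$ by leaving the vector in $\Omega^+\oplus\fg/\ft$ unchanged, because $\exp(fu_A)$ acts trivially on the $S$-fixed forms. For the same reason, changing $a$ by an exact form does not change the action. Twisting commutes with $T$, and the twisting actions for $S'\subset S$ are compatible. Put
$$K_S=(T/S)\times\hS .$$
This is a torus of dimension $r$, and we identify its Lie algebra with $\ft=\fs^\perp\oplus\fs$.

\begin{lem}\label{twist}
The group $K_S$ preserves the metric on $\cB^S$, the metric and connection on $E^S$, and the section $\Phi|_{\cB^S}$. Its stabilizers on $\cB_S$ are finite.
\end{lem}

\begin{proof}
Locally, represent points of $\cB^S$ by connections on a fixed reduction to the centralizer of $S$. Then $u_A$ does not depend on $A$, and twisting is a translation. It changes neither $F_A$ nor the action of $\nabla_A$ on $S$-fixed forms. This proves the first claim.

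Suppose $(\xi,u)\in\ft\oplus\fs$ acts trivially to first order at $[A]\in\cB_S$. Then $a\otimes u_A=d_A\zeta$ for some $\zeta$. Pairing with $u_A$ shows that $|u|^2a$ is exact, so $u=0$. Then $\xi\in\fs$.
\end{proof}

\subsection{Admissible perturbations}

A Fredholm section is locally proper, so $Z$ has a closed neighborhood on which $\Phi$ is proper. Let $\cU$ be the part of this neighborhood where $\|\Phi\|<\epsilon$. For small $\epsilon$, these sets form a basis of open neighborhoods of $Z$. The function $\|\Phi\|$ is invariant under the connected groups $T$ and $\hS$, so $\cU$ is $T$-invariant and $\cU\cap\cB^S$ is $\hS$-invariant.

We take $\epsilon$ so small that $\cU$ is a disjoint union of neighborhoods of the components of $Z$. By Chern--Weil theory we may also assume that, for $[A]\in\cU$, every $A$-parallel subbundle of $X\times\fg$ has $p_1=0$. We shall shrink $\cU$ once more in Subsection \ref{psf}.

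\begin{defn}
An {\bf admissible perturbation} is a $T$-equivariant $C^3$ section $p$ of $E|_{\cU}$, of finite $C^3$ norm, whose restriction to $\cU\cap\cB^S$ is $\hS$-invariant for every special $S$. We write $\Phi_p=\Phi+p$.
\end{defn}

Cover $Z$ by finitely many coordinate balls in $\cU$ on which $\Phi$ is $C^1$-close to a linear Fredholm operator. If the $C^1$ norm of $p$ is below a suitable constant, then the zeros of $\Phi_p$ lie in these balls, and $\Phi_p$ is Fredholm and proper on each of them. We then call $p$ \emph{small}. The zero set of a small perturbation is compact, and the zeros of nearby perturbations lie close to it. All perturbations below are admissible and small.

At a zero $x\in\cB^S$ of $\Phi_p$, the linearization $L:T_x\cB\to E_x$ splits under $S$ as
$$L=L^0\oplus\bigoplus_\ell L^\ell,\qquad L^\ell=\bigoplus_{\alpha\in R_S^+\cap\ell}L^\alpha .$$
The operator $L^0\oplus L^\ell$ is the linearization of the restriction of $\Phi_p$ to $\cB^{S_\ell}$. Therefore \emph{$L^0$ is invariant under $K_S$, while $L^\ell$ is invariant under $K_{S_\ell}$}.

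\begin{lem}\label{blocks}
Let $x\in\cB_S$ be a zero, with stabilizers $\Gamma\subset K_S$ and $\Gamma_\ell\subset K_{S_\ell}$. Decompose $L^0$ into isotypic blocks under $\Gamma$, and $L^\ell$ into isotypic blocks under $\Gamma_\ell$. The $\Gamma$-invariant block of $L^0$ has index $r$. All other blocks have index zero, and those of $L^\ell$ are complex linear.
\end{lem}

\begin{proof}
Let $S'$ be $S$ or $S_\ell$, write $x=[A]$, and let $\fl\subset X\times\fg$ be the parallel subbundle fixed by $S'$. Suppose that the element of $K_{S'}$ given by $t\in T$ and $u\in\fs'$ fixes $x$. Then a gauge transformation $g$ with $g(x_0)=t$ carries $A+a\otimes u_A$ to $A$. It commutes with $v_A$ for all $v\in\fs'$, so it preserves $\fl$. It is $A$-parallel on $\fl$, since $u_A$ acts trivially there.

Thus the stabilizer acts on $\fl$ by parallel automorphisms, and this induces its action on $T_x\cB^{S'}$ and $E_x^{S'}$. The isotypic subbundles of $\fl$ have $p_1=0$, so $D_A$ has index zero on each. The framing at $x_0$ adds the fiber $\fl_{x_0}$ to the equivariant index, and the second summand of $E$ subtracts $\fl_{x_0}/\ft$. So the equivariant index is the trivial representation $\ft$. Finally, the abelian group $\Gamma_\ell$ contains the circle $S/S_\ell$, which defines the complex structure.
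\end{proof}

\begin{lem}\label{ift}
If $x\in\cB^S$ is a zero of $\Phi_p$ at which every $L^\ell$ is invertible, then all zeros near $x$ of all perturbations near $p$ lie in $\cB^S$.
\end{lem}

\begin{proof}
In an $S$-equivariant chart, the moving component of the section vanishes on $\cB^S$, and its normal derivative is invertible. Apply the uniqueness statement in the implicit function theorem.
\end{proof}

\section{Transversality}

We do not ask that all solutions be cut out transversely. It suffices to control the directions normal to the strata.

\begin{defn}
Let $O\subset\cB_S$ be a $K_S$-orbit of zeros of $\Phi_p$. It is {\bf regular} if every $L^\ell$ is invertible at every point of $O$. It is {\bf simple} if $L^0$ is surjective along $O$ and there is exactly one line $\ell$ for which $L^\ell$ fails to be invertible somewhere on $O$. The perturbation $p$ is {\bf regular} if all its orbits of zeros are regular, and {\bf tame} if each of them is regular or simple.
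\end{defn}

The next proposition is proved in Section \ref{existence}. The groups $\Gamma$ and $\Gamma_\ell$ are the stabilizers of $x$, as above.

\begin{prop}\label{abundant}
Let $x\in\cU\cap\cB_S$.
\begin{enumerate}
\item[(i)] Every $\Gamma$-invariant vector in $E^S_x$ is the value at $x$ of an admissible perturbation.
\item[(ii)] Let $Q$ be a finite rank operator of one of two kinds: a $\Gamma$-equivariant map $T_x\cB^S\to E_x^S$ vanishing on the tangent space to $K_S\,x$, or a $\Gamma_\ell$-equivariant map between the $\ell$-parts of $T_x\cB$ and $E_x$. Extend $Q$ by zero. Then there is an admissible $p$ with $p(x)=0$ and $\nabla p(x)=Q$.
\end{enumerate}
Moreover, there is a countable set of admissible perturbations whose 1-jets approximate all of these 1-jets, at all $x$, arbitrarily closely.
\end{prop}

\begin{thm}\label{generic}
Any two perturbations lie in a separable Banach space $\Pi$ of admissible perturbations with the following properties. Among the small elements of $\Pi$, the regular ones are dense, and any two regular ones are joined by a path of tame ones.
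\end{thm}

\begin{proof}
Let $\Pi$ be the closed span in $C^3$ of the two given perturbations and the countable set of Proposition \ref{abundant}. Fix $S$ and a finite subgroup $\Gamma\subset K_S$. Let $M$ be the set of pairs $(x,p)$ such that $p\in\Pi$ is small and $x\in\cB_S$ is a zero of $\Phi_p$ with stabilizer $\Gamma$. The groups $\Gamma_\ell$ are determined by $\Gamma$. By Proposition \ref{abundant}(i) and Lemma \ref{blocks}, $M$ is a Banach manifold, and the projection $M\to\Pi$ is Fredholm of index $r$.

Divide the domain of the invariant block of $L^0$ by the tangent space to the orbit, so that all blocks have index zero. By Proposition \ref{abundant}(ii), the maps from kernel to cokernel of the various blocks can be varied independently. So the subsets of $M$ on which given blocks have given coranks are $C^2$ submanifolds of the expected codimension. A degenerate block contributes at least $1$ to the codimension, and at least $2$ if it is complex. Consider three kinds of locus.
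\begin{enumerate}
\item[(a)] $L^\ell$ is not invertible. The codimension is at least $2$. The locus is invariant under $(T/S)\times\hS_\ell$, which has dimension $r-1$.
\item[(b)] In addition, $L^0$ is not surjective. The codimension is at least $3$, and the same group acts.
\item[(c)] $L^\ell$ and $L^{\ell'}$ are not invertible, with $\ell\ne\ell'$. The codimension is at least $4$. The locus is invariant under $(T/S)\times(\hS_\ell\cap\hS_{\ell'})$, which has dimension $r-2$.
\end{enumerate}
These groups act locally freely and preserve the projection to $\Pi$. On local transversals to their orbits, the projection therefore has index at most $-1$ in case (a), and at most $-2$ in cases (b) and (c).

The perturbations which are not regular form the union of the images of the loci (a). Those which are not tame form the union of the images of (b) and (c). Indeed, if two lines degenerate on the same orbit, then they degenerate at a common point, because $\hS_\ell\hS_{\ell'}=\hS$. Countably many transversals suffice, so the Sard--Smale theorem \cite{Sm} and its transversality version give both claims.
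\end{proof}

\section{Orientations and Spectral Flow}

In this section we orient the strata, define the numbers $n_\alpha$, and determine how the counts change at a simple orbit.

\subsection{Orientations}\label{orient}

The determinant line of $D_A$ is trivial over $\cA$, and $\cG$ preserves its orientations. For $SU(2)$ this is a theorem of Donaldson \cite{D}. For simple $G$, the inclusion of a long root subgroup $SU(2)$ is an isomorphism on $\pi_i$ for $i\le3$ and is onto on $\pi_4$. So every gauge transformation is homotopic into $SU(2)$. Under this subgroup, $\fg$ is the sum of $su(2)$, trivial summands, and copies of $\CC^2$, and the latter are oriented by their complex structure. The general case follows by taking products.

The homology orientation gives an isomorphism $\ker D_\theta\to\operatorname{coker}D_\theta$, which for $b^+=0$ is $a\otimes\xi\mapsto\xi$. We orient the determinant line by declaring that the sum of $D_\theta$ and this isomorphism is positive. Every invertible operator which is joined to $D_A$ by a given Fredholm path then has a sign.

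Let $\iota:\fg\to T_x\cB$ be the infinitesimal action, and put
$$L^\flat=(\nabla F^+,\iota^*):T_x\cB\to\Omega^+\oplus\fg .$$
The infinitesimal action of $\cG$ is $-d_A$. So, up to the contractible choice of inner products used to form adjoints, $L^\flat$ is obtained from $D_A$ by cancelling the invertible block belonging to the Lie algebra of $\cG_0$. At a zero $x\in\cB^S$ of $\Phi_p$, the segment from $L^\flat$ to $(L,0):T_x\cB\to\Omega^+\oplus\fg/\ft\oplus\ft$ consists of $S$-equivariant Fredholm operators. This gives identifications
\begin{equation}\label{dets}
\det(L,0)\cong\det D_A,\qquad \det L^\alpha\cong\det\bigl(D_A\text{ on }V_\alpha\bigr).
\end{equation}
By Lemma \ref{twist}, the second is $\hS_\ell$-invariant for $\alpha\in\ell$.

The operators $L^\alpha$ are complex of index zero, so (\ref{dets}) orients $\det L^0$ relative to the Lie algebra $\ft$ of $K_S$, independently of the choice of $R_S^+$. Concretely, an orbit in $\cB_S$ with $L^0$ surjective has the sign of $(L^0,\mu)$. Here $\mu:T_x\cB^S\to\ft$ is any left inverse to the infinitesimal action of $K_S$.

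We use the Euler number of an equivariant Fredholm section \cite{CMS}. Suppose a compact group $K$ acts with finite stabilizers, and the section is oriented, of index $\dim K$, with compact zero set. Then each open and closed invariant subset $C$ of the zero set has a rational Euler number $e(C)$. It is obtained by integrating a pulled back Thom form over the quotient of a finite dimensional reduction. It is additive, invariant under compact oriented cobordism, and multiplicative under finite coverings. A transverse orbit contributes $\pm1/|\Stab|$. On $\cB_S$ we always take $K=K_S$.

\subsection{The reference operators}

For $\zeta\in\CC$, put $d_\zeta=d+\zeta a$ on complex valued forms, and let $D_\zeta=(-d_\zeta^*,d_\zeta^+)$. The operators $D_\zeta$ and $D_{\zeta+2\pi i}$ are conjugate by $e^{2\pi if}$. For $\zeta$ near $0$, the next lemma goes back to Taubes \cite{T2}.

\begin{lem}\label{strip}
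For any compact family of metrics there is $\delta_0>0$ such that $D_\zeta$ is invertible whenever $0<|\operatorname{Re}\zeta|\le\delta_0$.
\end{lem}

\begin{proof}
Since $b_1=1$, the Milnor exact sequence shows that the first homology of the infinite cyclic cover is a torsion module over $\CC[\ZZ]$. So $H^1(X;d_\zeta)=0$ for all but finitely many values of $e^\zeta$. The index of $D_\zeta$ is zero. It therefore suffices to show that, for small $\operatorname{Re}\zeta\neq0$, the equation $d_\zeta^+b=0$ implies $d_\zeta b=0$.

If not, there are convergent metrics, numbers $\zeta_j\notin i\RR$ converging to some $\zeta_\infty\in i\RR$, and anti-self-dual forms $\omega_j=d_{\zeta_j}b_j$ of unit $L^2$ norm. Since $d_{\zeta_j}\omega_j=0$, elliptic estimates give a smoothly convergent subsequence. Its limit $\omega$ is $d_{\zeta_\infty}$-closed and satisfies $\int_X\omega\wedge\bar\omega=-1$.

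Triangulate $X$. The twisted simplicial coboundary depends holomorphically on $\zeta$. Hence the space $N_\zeta$ of twisted 2-coboundaries is a holomorphic curve in a Grassmannian on a punctured neighborhood of $\zeta_\infty$, and it has a limit $N$ as $\zeta\to\zeta_\infty$. The cochain obtained by integrating $\omega$ lies in $N$. For imaginary $\zeta$, the form $\langle c\cup\bar c,[X]\rangle$ vanishes on $N_\zeta$. Approaching $\zeta_\infty$ along $i\RR$, we see that it vanishes on $N$. Thus $\int_X\omega\wedge\bar\omega=0$, a contradiction.
\end{proof}

\subsection{Periodic spectral flow}\label{psf}

Let $V\to X$ be a Hermitian bundle with a unitary connection $B$. The determinant lines of the operators $D_{B+2\pi ita}$ form a complex line bundle $\cL(V,B)$ over the circle $t\in\RR/\ZZ$. Our convention is $\det=(\Lambda^{\max}\ker)^*\otimes\Lambda^{\max}\operatorname{coker}$. An invertible operator has a canonical nonzero element in its determinant line, which in finite dimensions is its determinant.

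Let $\cT(V,B)$ be the set of homotopy classes of nowhere zero sections of $\cL(V,B)$. It is a $\ZZ$-torsor, where $\sigma+1$ is the class of $e^{2\pi it}\sigma$. Paths of connections and metrics transport these torsors, and direct sums correspond to tensor products of sections. For the trivial line bundle, the invertible loops $D_{\pm\delta+2\pi it}$ define two classes $\sigma_\pm$. By Lemma \ref{strip}, they are independent of the small number $\delta>0$ and are preserved by transport along paths of metrics. The same holds for changes of $a$ by exact forms, since these conjugate $d_\zeta$.

\begin{lem}\label{nu}
For flat $B$ there is a function $\nu:\cT(V,B)\to\RR$ with $\nu(\sigma+1)=\nu(\sigma)+1$. It is invariant under isomorphisms and under deformations of the flat connection, the metric and $a$. It is additive under direct sums. It takes the same value on $\sigma$ and on the section $t\mapsto\overline{\sigma(-t)}$ of $\cL(\bar V,\bar B)$.
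\end{lem}

\begin{proof}
The reduced Chern character of a flat bundle vanishes rationally, so $V^{\oplus N}$ is trivial for some $N$. Choose a unitary trivialization $V^{\oplus N}\cong X\times\CC^m$. Transport $\sigma^{\otimes N}$ along the segment from $B^{\oplus N}$ to the product connection, and let $w_\pm\in\ZZ$ be its difference from $\sigma_\pm^{\otimes m}$. Let $cs$ denote the Chern--Simons 3-form in this trivialization, and set
\begin{equation}\label{nudef}
\nu(\sigma)=\frac1N\Bigl(\frac{w_++w_-}2-c\int_Xa\wedge cs(B^{\oplus N})\Bigr).
\end{equation}
We choose the constant $c$ so that this is independent of the trivialization.

Changing the trivialization by $g:X\to U(m)$ changes the integral by $\int_Xa\wedge y_3$, where $y_3\in H^3(X)$ is the pullback under $g$ of the standard class. It changes both $w_\pm$ by the Chern number of the determinant line over a 2-torus. This torus has coordinates $t$ and $t'$, the second being the loop defined by $g$. The coefficient bundle of the family has Chern character
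$$(1+dt\wedge a)\bigl(m+dt'\wedge(y_1+y_3)\bigr),\qquad y_j\in H^j(X),$$
up to universal signs. The characteristic class of the operator has components only in degrees $0$ and $4$. By the families index theorem \cite{AS}, the Chern number is therefore a universal multiple of $\int_Xa\wedge y_3$. Take $c$ to be this multiple.

Both terms of (\ref{nudef}) are additive, which gives additivity and independence of $N$. For flat $B$ the form $cs$ is closed, and the integral is locally constant on the space of flat connections. This gives deformation invariance. Conjugation combined with $t\mapsto-t$ preserves $\sigma_\pm$, the $\ZZ$-action, and the integral.
\end{proof}

For $\alpha\in R_S$, the torsors $\cT(V_\alpha,A)$ form a covering space of $\cB^S$. Over the compact set $Z\cap\cB^S$, the function $\nu$ is a section of the locally constant sheaf of $\ZZ$-equivariant real functions on these torsors. Such a section extends to a neighborhood, uniquely as a germ. We shrink $\cU$ so that all these extensions are defined over $\cU\cap\cB^S$ and satisfy the identities of Lemma \ref{nu}. Thus $\nu$ is computed by transporting $\sigma$ to a nearby flat connection, just as $\widehat A$ is used in (\ref{BH}).

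Now let $x=[A]\in\cB^S$ be a zero of $\Phi_p$, and suppose $L^\alpha$ is invertible along $\hS x$. Twisting by $u$ changes the connection on $V_\alpha$ by $2\pi i\alpha(u)a$. So by (\ref{dets}), the pullback of $\det L^\alpha$ to $\hS$ is the pullback of $\cL(V_\alpha,A)$ under $\alpha:\hS\to\RR/\ZZ$. Choose a nowhere zero section $\sigma$ of $\cL(V_\alpha,A)$. The canonical section of $\det L^\alpha$ equals $\varphi\cdot\alpha^*\sigma$ for a map $\varphi:\hS\to\CC^*$. This map is invariant under $\hS_\ell$, where $\ell$ is the line through $\alpha$. Hence its class in $H^1(\hS;\ZZ)\subset\fs^*$ is $m\alpha$ for a rational number $m$.

\begin{defn}
The {\bf periodic spectral flow} is $n_\alpha(x)=\nu(\sigma)+m$. It does not depend on $\sigma$. If it is defined for all $\alpha\in R_S$, the {\bf weight} of $x$ is
$$P_S(x)=(-1)^{\dim S}\sum_I\prod_{\alpha\in I}n_\alpha(x),$$
where $I$ runs over the subsets of $R_S^+$ which are bases of $\fs^*$. In particular, $P_{\{1\}}=1$.
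\end{defn}

The function $n_\alpha$ is locally constant in $(x,p)$ on the set where it is defined. By Lemma \ref{nu}, $n_{-\alpha}=n_\alpha$, so $P_S$ does not depend on the choice of $R_S^+$. Put $n_\ell=\sum_{\alpha\in R_S^+\cap\ell}n_\alpha$.

\begin{lem}\label{deletion}
Suppose $P_S(x)$ is defined. Regard $x$ also as a point of $\cB^{S_\ell}$. Then
$$P_S(x)=P'-n_\ell(x)\,P_{S_\ell}(x),$$
where $P'$ and $P_{S_\ell}(x)$ are polynomials in the numbers $n_\beta(x)$ with $\beta\notin\ell$.
\end{lem}

\begin{proof}
For $\beta'\in R_{S_\ell}$, the bundle $V_{\beta'}$ and the operator $L^{\beta'}$ are the direct sums of the $V_\beta$ and $L^\beta$ over the weights $\beta\in R_S$ restricting to $\beta'$. Both $\nu$ and the class of $\varphi$ are additive, so $n_{\beta'}=\sum n_\beta$. Substituting this into $P_{S_\ell}$ gives $(-1)^{\dim S-1}\sum_J\prod_{\beta\in J}n_\beta$, where $J\subset R_S^+$ runs over the sets which restrict to a basis of $\fs_\ell^*$. A basis of $\fs^*$ contains at most one element of $\ell$. Those which contain one are exactly the unions of such a $J$ with an element of $R_S^+\cap\ell$.
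\end{proof}

\subsection{Bifurcations}

Let $p$ be tame. Lemma \ref{ift} describes the zeros of all nearby perturbations.

Near a regular orbit of $p$, the zeros lie on regular orbits in the same stratum. Near a simple orbit $O\subset\cB_S$ with line $\ell$, they lie in $\cB^{S_\ell}$. Those in $\cB_S$ form a single orbit. It is the continuation of $O$ given by the implicit function theorem, and has the same sign and stabilizer as $O$. The remaining zeros near $O$ lie on regular orbits in $\cB_{S_\ell}$. By compactness, $p$ has finitely many simple orbits.

Let $p_{-1}$ and $p_1$ be regular perturbations close to $p$, and let $p_\tau$, $\tau\in[-1,1]$, be the segment joining them. Write $O_\tau$ for the continuation of a simple orbit $O$, and put
$$\Delta(O)=n_\ell(O_1)-n_\ell(O_{-1}).$$
For a special torus $S'$, consider the zeros of $\Phi_{p_{\pm1}}$ in $\cB_{S'}$ which do not lie on any $O_{\pm1}$. Divide them into the level sets $C$ of $P_{S'}$, and let $N_{S'}(\pm1)=\sum_Ce(C)P_{S'}(C)$.

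\begin{prop}\label{bif}
We have
$$N_{S'}(1)-N_{S'}(-1)=\sum_Oe(O)\,\Delta(O)\,P_{S'}(O),$$
where the sum is over the simple orbits $O\subset\cB_S$ whose line $\ell$ satisfies $S_\ell=S'$.
\end{prop}

\begin{proof}
Consider the parameterized zero set in $\cB_{S'}\times[-1,1]$, with the continuations of simple orbits removed. The weight $P_{S'}$ is locally constant on it. It fails to be compact only by accumulating on the orbits $O_\tau$ which occur in the sum. Near each of these, $P_{S'}$ has the constant value $P_{S'}(O)$.

Near such an orbit, replace $\cB^{S'}$ by its real oriented blow-up along $\cB^S$, and divide the $\ell$-component of the section by the radial coordinate. The zeros on the new boundary face are the triples
\begin{equation}\label{face}
(\tau,y,v)\quad\text{with}\quad y\in O_\tau,\quad\|v\|=1,\quad L^\ell_{\tau,y}v=0 .
\end{equation}
None of them has $\tau=\pm1$. Since $L^\ell$ is Fredholm, the parameterized zero set is now compact, and $K_{S'}$ acts on it with finite stabilizers. By cobordism invariance,
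$$N_{S'}(1)-N_{S'}(-1)=\sum_Ob(O)P_{S'}(O),$$
where $b(O)$ is the suitably oriented Euler number of (\ref{face}). We must show that $b(O)=e(O)\Delta(O)$.

Write $S=S'\times U$, where $U=\exp(\RR u)$ is a circle and $u$ is a primitive lattice vector. We may assume that $R_S^+\cap\ell$ consists of weights $\alpha$ with $k_\alpha=\alpha(u)>0$. Pull (\ref{face}) back under the covering $K_S\to O_\tau$, which has degree $|\Gamma|$, and divide by $(T/S)\times\hS'$. What remains is the $U$-equivariant family of operators $\bigoplus_\alpha L^\alpha$ over a cylinder $[-1,1]\times\widehat U$, with coordinates $(\tau,t)$. Its Euler number is $|\Gamma|\,b(O)$.

Deform each $L^\alpha$ relative to the boundary of the cylinder, so that their determinants have simple zeros at distinct points. A zero of $\det L^\alpha$ gives one transverse $U$-orbit in (\ref{face}), with stabilizer of order $k_\alpha$. It contributes $\varepsilon\,\mathrm{sign}(O)/k_\alpha$ times the local degree of $\det L^\alpha$ in the coordinates $(\tau,t)$, where $\varepsilon$ is a universal sign.

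To find $\varepsilon$, consider the model
$$(t,v)\mapsto(\tau+it+|v|^2)\,v,\qquad (t,v)\in\RR\times\CC,$$
where $U$ acts on $v$ with weight $k>0$. The fixed solution $v=0$ has positive sign, and the local degree of $\tau+it$ is $+1$. For $\tau>0$ there are no other solutions. For $\tau<0$ there is one further orbit, through $t=0$, $v=\sqrt{-\tau}$. At that point, up to positive factors, the operator $(\mu,L)$ sends $(\dot t,\operatorname{Re}\dot v,\operatorname{Im}\dot v)$ to $(\operatorname{Im}\dot v,\operatorname{Re}\dot v,\dot t)$. So this orbit counts $-1/k$, and the count increases by $1/k$ as $\tau$ crosses zero. Hence $\varepsilon=1$.

The sum of the local degrees of $\det L^\alpha$ is the change in its winding number around $\widehat U$. By the definition of $n_\alpha$, this is $k_\alpha\bigl(n_\alpha(O_1)-n_\alpha(O_{-1})\bigr)$. Summing over $\alpha$ gives $|\Gamma|\,b(O)=\mathrm{sign}(O)\,\Delta(O)$, as required.
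\end{proof}

\section{The Invariant}

We now define $\lambda_G(X)$ and prove Theorem \ref{main}.

\subsection{The case $b^+=0$}

Let $Z_0$ be a union of components of $Z$, and let $\cU_0$ be the corresponding part of $\cU$. Suppose $p$ is regular on $\cU_0$. By Lemma \ref{ift}, the zeros in $\cU_0\cap\cB_S$ form a compact set. Divide it into the level sets $C$ of the numbers $n_\alpha$, and put
$$\Lambda(Z_0,p)=\frac1{|W|}\sum_S\sum_Ce(C)\,P_S(C).$$

\begin{thm}\label{indep}
The number $\Lambda(Z_0)=\Lambda(Z_0,p)$ is independent of the regular perturbation $p$. It is also independent of $\cU$, $a$, $T$, $x_0$ and the metric.
\end{thm}

\begin{proof}
Let $p$ be tame, and let $p_{\pm1}$ be nearby regular perturbations. The difference $|W|\bigl(\Lambda(Z_0,p_1)-\Lambda(Z_0,p_{-1})\bigr)$ has two parts. By Proposition \ref{bif}, the zeros which do not continue simple orbits contribute
$$\sum_Oe(O)\Delta(O)P_{S_\ell}(O).$$
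Along $O_\tau$, the numbers $n_\beta$ with $\beta\notin\ell$ are constant. So by Lemma \ref{deletion}, the orbits $O_{\pm1}$ contribute the negative of the same sum.

Thus $\Lambda(Z_0,\cdot)$ is constant on the regular perturbations near any tame one. By Theorem \ref{generic}, it takes the same value on any two regular perturbations.

Two choices of $\cU$ give the same number for sufficiently small $p$. The twisting action and $\nu$ do not depend on $a$, and all maximal tori are conjugate. After identifying the bundles of self-dual forms, a small change of metric changes $\Phi$ by a small admissible perturbation, since $F_A$ is invariant under twisting. It preserves the orientation and, by Lemma \ref{nu}, the function $\nu$. So $\Lambda(Z_0)$ is locally constant, and hence constant, on the space of metrics. Finally, any two base points are related by a diffeomorphism isotopic to the identity.
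\end{proof}

\begin{defn}
If $b^+=0$, set $\lambda_G(X)=\Lambda(Z)-c_G$, where $c_G$ is the value of $\Lambda(Z)$ for $S^1\times S^3$.
\end{defn}

This is formula (\ref{formula}). The construction is natural under diffeomorphisms preserving the orientation and homology orientation.

\subsection{The case $b^+>0$}\label{plus}

Here the reduction to $T$ makes it possible to remove all infinite stabilizers with a self-dual form, as one does in Seiberg--Witten theory. Let $\cH^+$ be the space of harmonic self-dual forms. Call $\eta=\sum\omega_i\otimes\xi_i\in\cH^+\otimes\ft$ \emph{generic} if $\langle\eta,u\rangle\in\cH^+$ is nonzero whenever $u$ spans the Lie algebra of a one-dimensional special torus. The generic elements form the complement of finitely many linear subspaces of codimension $b^+$. Define a $T$-equivariant section by
$$p_\eta([A])=\Bigl(\sum\omega_i\otimes(\xi_i)_A,\;0\Bigr).$$

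\begin{lem}
If $\cU$ is small and $\eta$ is generic, then every zero of $\Phi+p_\eta$ in $\cU$ has finite stabilizer in $T$.
\end{lem}

\begin{proof}
Every nontrivial special torus contains a one-dimensional one, say $S$ with $\fs=\RR u$. Suppose $[A]\in\cU\cap\cB^S$. The class of the closed form $\langle F_A,u_A\rangle$ is locally constant on $\cB^S$ and vanishes on $Z\cap\cB^S$. So it vanishes if $\cU$ is small.

The line bundle spanned by $u_A$ and its complement are parallel, so the minimizing property of $\xi_A$ gives $\langle\xi_A,u_A\rangle\equiv\langle\xi,u\rangle$. Hence the harmonic part of $\langle F_A^++p_\eta,u_A\rangle$ is $\langle\eta,u\rangle\ne0$.
\end{proof}

For small generic $\eta$, the zero set is compact and has an Euler number $e(\eta)$ with respect to $T$. By cobordism invariance, $e(\eta)$ depends only on the component of the generic set containing $\eta$.

\begin{defn}\label{defplus}
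If $b^+>0$, let $\lambda_G(X)$ be the average of $e(\eta)/|W|$ over these components. There is only one component if $b^+\ge2$.
\end{defn}

Along a path of metrics, the spaces $\cH^+$ form a vector bundle and the components correspond bijectively. So cobordism invariance also gives independence of the metric, and the other choices are treated as before. This completes the construction of the invariant.

\subsection{Isolated components}

\begin{proof}[Proof of Theorem \ref{main}(i)]
In both cases the definition is a sum over the components of $Z$. Suppose $Z_0$ consists of irreducibles. Near $Z_0$ no perturbation is needed, and the contribution is $|W|^{-1}$ times the Euler number of $(F^+,0)$ with respect to $T$.

Choose a $G$-equivariant finite dimensional reduction $M$ of $F^+$ near $Z_0$. Then $M/T\to M/G$ is an orbifold fiber bundle with fiber $G/T$. Its vertical tangent bundle is the extra summand $\fg/\ft$ of $E$, and the orientation convention of Subsection \ref{orient} orients both copies of $\fg/\ft$ alike. Integrating the Euler class along the fiber gives the factor $\chi(G/T)=|W|$. What remains is the Euler number of $F^+$ with respect to $G$.
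\end{proof}

\begin{lem}\label{abelian}
Under the homological hypotheses of Theorem \ref{main}(ii), the representations with abelian image form a component $Z_{ab}\cong G$ of $Z$, and $\Lambda(Z_{ab})=c_G$.
\end{lem}

\begin{proof}
Choose a loop $\gamma$ at $x_0$ with $\int_\gamma a=1$. Holonomy around $\gamma$ identifies $Z_{ab}$ with $\Hom(\ZZ,G)=G$. At the point $g\in G$, the adjoint bundle is a sum of flat line bundles. By hypothesis, its $H^0$ and $H^1$ are both isomorphic to $\ker(\Ad g-1)$, and then $H^+=0$ by the index. So $F^+$ vanishes transversely along $Z_{ab}$, which is therefore a component.

Fix a regular element $\xi\in\ft$, let $\pr:\fg\to\fg/\ft$ be the projection, and perturb by
$$p([A])=\bigl(0,\;\epsilon\,\pr\Ad(\mathrm{hol}_\gamma A)\,\xi\bigr).$$
This is admissible, because twisting multiplies the holonomy by an element of $T$. The zero set is the normalizer $N(T)\subset G$. Along it, the derivative of the second component on $TG$ is onto $\fg/\ft$, so $p$ is regular.

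We claim that no ingredient of $\Lambda(Z_{ab},p)$ depends on $X$. This is clear for the zero set and the group actions. Along $G$, the determinant line of $L^\flat$ is that of $\iota^*:T_gG\to\fg$, and its orientation is fixed at $g=1$. So the signs do not depend on $X$.

Each $V_\alpha$ is a sum of line bundles with connections $d+2\pi ita$, for which the integral in (\ref{nudef}) vanishes. Evaluation at $x_0$ and integration over $\gamma$ map the complex $\Omega^0\to\Omega^1\to\Omega^+$ of $d_\zeta$ to the twisted cellular complex of the circle. By hypothesis this is a quasi-isomorphism for $\zeta\in i\RR$, and hence for $\zeta$ in a thin strip. So $\sigma_\pm$ and the canonical sections of $\det L^\alpha$ can all be read off from the circle, and the $n_\alpha$ do not depend on $X$. For $S^1\times S^3$ we have $Z=Z_{ab}$, so the common value is $c_G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
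If $Z=Z_{ab}$, then $\lambda_G(X)=0$ by Lemma \ref{abelian}. This proves (ii). A $\ZZ[\ZZ]$-homology $S^1\times S^3$ satisfies the hypotheses of the lemma. For $SU(2)$, the set $Z\setminus Z_{ab}$ consists of irreducibles with stabilizer $\{\pm1\}$. By (i), $\lambda_{SU(2)}(X)$ is half their signed count, while $\lambda_{FO}(X)$ is by definition a quarter of it \cite{RS}. The orientation conventions may differ by a universal sign.
\end{proof}

\subsection{Products}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Give $X=S^1\times Y$ a product metric, with coordinate $s\in\RR/\ZZ$ and orientation $ds\wedge\mathrm{vol}_Y$. Take $a=ds$ and $x_0\in\{0\}\times Y$. By Lemma \ref{abelian}, $\lambda_{SU(3)}(X)=\Lambda(Z\setminus Z_{ab})$. We compute this with a perturbation coming from $Y$.

\smallskip\noindent
\emph{The solutions.} Write a connection as $A(s)+\beta(s)\,ds$, and identify self-dual forms with 1-forms on $Y$. For a holonomy perturbation $h$ as in \cite{BH}, consider the equation
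\begin{equation}\label{flow}
\partial_sA-d_A\beta+*F_A-4\pi^2\nabla h(A)=0 .
\end{equation}
The last term is gauge equivariant and does not involve $\beta$, so it is invariant under twisting. It is smooth on the Sobolev completions, with derivatives controlled by a $C^N$ norm of the functions defining $h$ \cite[\S3]{KM}. The transversality argument of \cite[\S3]{BH} applies equally in $C^N$. So we may assume that this term is a small admissible perturbation and that $\cM_h$ is regular in the sense of \cite{BH}.

Along a solution of (\ref{flow}), the function $\CS+h$ is monotone and periodic. So the solutions are the mapping tori of pairs $(A,g)$, with $A$ perturbed flat and $g\in\Stab A$. Those near $Z\setminus Z_{ab}$ have $[A]\in\cM_h^*\cup\cM_h^r$.

For $g=1$, the linearization of (\ref{flow}), together with the gauge fixing operator $-d_A^*$, is $\partial_s+K(A,h)$ acting on $(-\dot\beta,\dot A)$. Its nonzero Fourier modes are complex and invertible, so signs are determined by $K(A,h)$. Our orientation makes $K_\theta+\delta$ positive.

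Fix a regular element $\xi\in\ft$. Choose a smooth $G$-equivariant map $\phi$ from framed connections on $Y$ to $\fg$ which takes the value $\xi$ at one representative of each orbit in $\cM_h^*\cup\cM_h^r$. This is possible by the slice theorem, provided that the reducible representatives are chosen with stabilizer
$$H=\{\mathrm{diag}(z,z,z^{-2})\}\subset T .$$
Perturb the second component of $\Phi$ by $\epsilon\,\pr\phi(A(0))$, which is admissible. On the $G$-orbit of a chosen representative, this term vanishes exactly on the $N(T)$-orbit. Its derivative in the directions $\fg/\ft$ is a complex linear isomorphism. Thus the total perturbation is regular. Replacing $\iota^*$ by this derivative and $\mu$ changes neither signs nor winding numbers, since the derivative has positive real determinant and is constant under twisting.

\smallskip\noindent
\emph{Irreducibles.} An orbit $[A]\in\cM_h^*$ gives three $G$-orbits on $X$, one for each $g\in\ZZ_3$. They have the same sign. Indeed, tensoring with a flat $\ZZ_3$-bundle is a symmetry of order three of the connected space $\cB$ and its determinant line, so it preserves orientation. The common sign is $(-1)^{\Sf(\theta,A)}$. Each of the three $G$-orbits contains six $T$-orbits of zeros, with stabilizer $\ZZ_3$. The contribution of $[A]$ is therefore
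$$\tfrac16\cdot3\cdot6\cdot\tfrac13\cdot(-1)^{\Sf(\theta,A)}=(-1)^{\Sf(\theta,A)}.$$

\smallskip\noindent
\emph{Reducibles.} An orbit $[A]\in\cM_h^r$ gives the zero set $N(T)/H\times\widehat H$. This consists of six free $K_S$-orbits, with $S$ conjugate to $H$. The kernel of $K(A,h)$ is the twisting direction, on which $\mu$ is the identity. So each orbit has the sign of $K(A,h)+\delta$, which is $-(-1)^{\Sf(\theta,A)}$. There is a single weight $\alpha\in R_S^+$, with $V_\alpha\cong\fh^\perp$, and $P_S=-n_\alpha$. Thus $[A]$ contributes $(-1)^{\Sf(\theta,A)}n_\alpha$.

It remains to compute $n_\alpha$. It is the value of $\nu$ on the class of the invertible loop $\partial_s+2\pi it+K(A,h)$ on $V_\alpha$. When an eigenvalue $\kappa$ of $K$ crosses zero upwards, the class of such a loop increases by one, as the scalar $\kappa+2\pi it$ shows.

The kernel of $K_\theta$ consists of 0-forms, so $\sigma_\pm$ are the classes of $\partial_s+2\pi it+K_\theta\mp\delta$. On $\CC^2$ this kernel has complex dimension two, and the complex spectral flow is half the real one. In (\ref{nudef}) we may take $N=1$, and we obtain
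$$w_-=\tfrac12\Sf_{\fh^\perp}(\theta,A),\qquad w_+=w_-+2 .$$
Hence $n_\alpha=\frac12\Sf_{\fh^\perp}(\theta,A)+1-c'\CS(\widehat A)$ for a universal constant $c'$. This expression is gauge invariant. By \cite[\S4.2]{BH}, a gauge transformation of degree one raises $\Sf_{\fh^\perp}$ by $4$ and $\CS$ by $1$. So $c'=2$, and
$$n_\alpha=\tfrac12\bigl(\Sf_{\fh^\perp}(\theta,A)-4\CS(\widehat A)+2\bigr).$$
Adding the contributions gives (\ref{BH}).
\end{proof}

\section{Existence of Perturbations}\label{existence}

It remains to prove Proposition \ref{abundant}. The difficulty is that an admissible perturbation must be invariant under a different group on each fixed set. We construct it on one fixed set and extend it along geodesics, which respects all of these groups at once.

\begin{proof}[Proof of Proposition \ref{abundant}]
For (i), and for operators $Q$ of the first kind, put $S'=S$. For operators of the second kind, put $S'=S_\ell$.

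Take a small geodesic slice at $x$ for the action of $K_{S'}$ on $\cB^{S'}$, and trivialize $E^{S'}$ over it by radial parallel transport. On the slice, multiply the given constant vector, or the linear map $Q$, by a radial cutoff function. The result is equivariant under the stabilizer of $x$. So it extends to a $K_{S'}$-equivariant section $p'$ of $E^{S'}$, supported near the compact orbit $K_{S'}x$. If $S'=S_\ell$, then $p'$ vanishes on $\cB^S$, because $Q$ kills the $S$-fixed vectors.

Now extend $p'$ to $\cB$. For $y\in\cB^{S'}$ and a short vector $v$ normal to $\cB^{S'}$ at $y$, let $p(\exp_yv)$ be the parallel transport of $p'(y)$ along the geodesic, multiplied by a cutoff function of $\|v\|^2$ which equals $1$ near $0$. Then $p$ is smooth and $T$-equivariant, and it has the required 1-jet at $x$. We choose the supports so small that $p$ is supported in $\cU$, that its $C^3$ norm is finite, and that every point of its support has $T$-stabilizer contained in that of $x$.

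We check invariance under twisting on $\cB^{S''}$, for each special torus $S''$. There are three cases.

If $S''\not\subset S$, then $\cB^{S''}$ misses the support of $p$.

If $S''\subset S$ but $S''\not\subset S'$, then $S'=S_\ell$, and $S'$ and $S''$ together generate $S$. A point $\exp_yv$ fixed by $S''$ then has $y\in\cB^S$. So $p$ vanishes on $\cB^{S''}$.

If $S''\subset S'$, then $\cB^{S''}$ is totally geodesic, contains $\cB^{S'}$, and $E^{S''}$ is parallel along it. So the restriction of $p$ to $\cB^{S''}$ is obtained from $p'$ by the same recipe, using only the metric on $\cB^{S''}$ and the connection on $E^{S''}$. By Lemma \ref{twist}, these are $\hS''$-invariant. So is $p'$, since $\hS''\subset\hS'$. Hence $p$ is $\hS''$-invariant on $\cB^{S''}$, and $p$ is admissible.

For the last assertion, note that there are countably many pairs $(S,\Gamma)$. Over the points with given $(S,\Gamma)$, the 1-jets in (i) and (ii) form a second countable space, because their linear parts have finite rank. The condition that a jet lie within $1/n$ of the jet of a given perturbation is open. By the Lindel\"of property, countably many perturbations suffice for each $n$.
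\end{proof}

\begin{thebibliography}{BHK}

\bibitem[AS]{AS} M.~F.~Atiyah and I.~M.~Singer, \emph{The index of elliptic operators IV}, Ann. of Math. {\bf 93} (1971), 119--138.

\bibitem[BZ]{BZ} S.~Bai and B.~Zhang, \emph{Equivariant Cerf theory and perturbative $SU(n)$ Casson invariants}, arXiv:2009.01118.

\bibitem[BH]{BH} H.~U.~Boden and C.~M.~Herald, \emph{The $SU(3)$ Casson invariant for integral homology 3-spheres}, J. Differential Geom. {\bf 50} (1998), 147--206; arXiv:math/9809124.

\bibitem[BHK]{BHK} H.~U.~Boden, C.~M.~Herald and P.~A.~Kirk, \emph{An integer valued $SU(3)$ Casson invariant}, arXiv:math/0008085.

\bibitem[CLM]{CLM} S.~E.~Cappell, R.~Lee and E.~Y.~Miller, \emph{A perturbative $SU(3)$ Casson invariant}, Comment. Math. Helv. {\bf 77} (2002), 491--523.

\bibitem[CMS]{CMS} K.~Cieliebak, I.~Mundet i Riera and D.~A.~Salamon, \emph{Equivariant moduli problems, branched manifolds, and the Euler class}, Topology {\bf 42} (2003), 641--700.

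\bibitem[tD]{tD} T.~tom Dieck, \emph{Transformation Groups}, de Gruyter, 1987.

\bibitem[D]{D} S.~K.~Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. {\bf 26} (1987), 397--428.

\bibitem[FO]{FO} M.~Furuta and H.~Ohta, \emph{Differentiable structures on punctured 4-manifolds}, Topology Appl. {\bf 51} (1993), 291--301.

\bibitem[K]{K} P.~B.~Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. {\bf 70} (2005), 59--112.

\bibitem[KM]{KM} P.~B.~Kronheimer and T.~S.~Mrowka, \emph{Knot homology groups from instantons}, J. Topol. {\bf 4} (2011), 835--918.

\bibitem[Ma]{Ma} L.~Ma, \emph{Surgery and excision for Furuta--Ohta invariants on homology $S^1\times S^3$}, arXiv:2006.04197.

\bibitem[Mar]{Mar} S.~Martin, \emph{Symplectic quotients by a nonabelian group and by its maximal torus}, arXiv:math/0001002.

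\bibitem[MRS]{MRS} T.~Mrowka, D.~Ruberman and N.~Saveliev, \emph{Seiberg--Witten equations, end-periodic Dirac operators, and a lift of Rohlin's invariant}, J. Differential Geom. {\bf 88} (2011), 333--377.

\bibitem[RS]{RS} D.~Ruberman and N.~Saveliev, \emph{Casson-type invariants in dimension four}, arXiv:math/0501090.

\bibitem[Sm]{Sm} S.~Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. {\bf 87} (1965), 861--866.

\bibitem[T1]{T1} C.~H.~Taubes, \emph{Casson's invariant and gauge theory}, J. Differential Geom. {\bf 31} (1990), 547--599.

\bibitem[T2]{T2} C.~H.~Taubes, \emph{Gauge theory on asymptotically periodic 4-manifolds}, J. Differential Geom. {\bf 25} (1987), 363--430.

\end{thebibliography}

\end{document}
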